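\documentclass{amsart}

\usepackage{amsmath, amssymb, amscd}
\usepackage{hyperref}

\usepackage[OT2,OT1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ep}{E_{p^\infty}}
\newcommand{\MHS}{{\mathfrak M}_H(\Sigma)}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{convention}{Convention}

\begin{document}

\title[Half of the branches of a Selmer group]{Half of the branches of the Selmer group over $\QQ(\mu_{p^\infty})$ vanish}
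\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\QQ$. We prove that, as $p$ tends to infinity through primes of good ordinary reduction, a proportion of at least $\frac12-o(1)$ of the $p-1$ branches of the $p$-adic $L$-function of $E$ are units, and that the $\mu$-invariants of all the branches add up to at most $(\frac12+o(1))p$. If $E$ has no complex multiplication, the corresponding eigenspaces of the Selmer group over $\QQ(\mu_{p^\infty})$ are zero. On these branches the Akashi series over every false Tate curve extension is a product of local factors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $E$ be an elliptic curve over $\QQ$ of conductor $N$, and let $p\geq5$ be a prime of good ordinary reduction. Put $K=\QQ(\mu_p)$ and $K_\infty=\QQ(\mu_{p^\infty})$. Then $\Gal(K_\infty/\QQ)=\Delta\times\Gamma$, with $\Delta=(\ZZ/p\ZZ)^\times$ and $\Gamma=1+p\ZZ_p$. We write $\Sel(E/L)$ for the $p$-primary Selmer group over an algebraic extension $L$ of $\QQ$, and $\cC(E/L)$ for its Pontryagin dual.

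The simplest noncommutative $p$-adic Lie extensions are the false Tate curve extensions
\[
F_\infty=K_\infty(m^{1/p^\infty})\qquad(m>1\text{ an integer}).
\]
Let $\Sigma=\Gal(F_\infty/K)$ and $H=\Gal(F_\infty/K_\infty)\cong\ZZ_p$. For large classes of $p$-adic Lie extensions, Zerbes \cite{zerbes09,zerbes} expresses the Akashi series of the Selmer group as the cyclotomic characteristic element times local factors. She assumes that the dual Selmer group lies in the category $\MHS$ of \cite{cfksv}. Her formula takes the cyclotomic characteristic element as given, and the standard way to verify her hypothesis is to show that this element has $\mu$-invariant zero. For false Tate curve extensions, both matters lead to the module $\cC(E/K_\infty)$.

This module is the sum of $p-1$ eigenspaces, or \emph{branches}, one for each character $\chi$ of $\Delta$. Likewise the $p$-adic $L$-function of $E$ has $p-1$ branches $L_p(E,\chi,T)\in\Lambda(\Gamma)\cong\ZZ_p[[T]]$. Let $\mu_\chi$ be the $\mu$-invariant of $L_p(E,\chi,T)$. When $E[p]$ is irreducible, one expects the algebraic and analytic $\mu$-invariants to vanish on every branch. For $\chi=1$ this is Greenberg's conjecture \cite[Conjecture 1.11]{greenberg}.

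The results of Greenberg and Vatsal \cite{gv} for reducible $E[p]$ apply to only finitely many $p$ for a given curve. For large $p$, Chakravarthy \cite{chakravarthy} proved that $\mu\leq1$ on the trivial branch by estimating the size of modular symbols. Geng and Zhai \cite{gengzhai} recently sharpened this to $\mu=0$, and they discuss nontrivial branches in \cite[\S8]{gengzhai}. These proofs for the trivial branch exhibit a nonzero rational integer which is too small to be divisible by the relevant power of $p$. For a typical $\chi$, the corresponding number lies in a cyclotomic field of large degree in which $p$ splits completely. Its norm is then far larger than $p$, so this reasoning cannot be applied to one branch at a time. We apply it to many branches at once.

\subsection{Statement of the main results}

Throughout, ``large'' means larger than a constant depending only on $E$. We put
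\[
\varepsilon_p=\frac{2\log\log p}{\log p}.
\]

\begin{thm}\label{analytic}
Let $E$ be any elliptic curve over $\QQ$, and let $p$ be a large prime of good ordinary reduction.
\begin{enumerate}
\item $L_p(E,\chi,T)$ is a unit of $\Lambda(\Gamma)$ for at least $(\frac12-\varepsilon_p)(p-1)$ nontrivial characters $\chi$ of $\Delta$.
\item For every divisor $d$ of $p-1$,
\[
\sum_{\chi\text{ of order }d}\mu_\chi\leq\varphi(d)\Big(1-\frac{\log\varphi(d)}{2\log p}+\varepsilon_p\Big).
\]
In particular, if $\varphi(d)>(\log p)^4$, then $\mu_\chi=0$ for some $\chi$ of order $d$.
\item The sum of $\mu_\chi$ over all characters of $\Delta$ is at most $(\frac12+\varepsilon_p)(p-1)$.
\end{enumerate}
\end{thm}

We know of no earlier result giving $\mu=0$ on a positive proportion of the branches for all large $p$. Part (1) gives $\lambda=0$ on these branches too.

\begin{definition}
A nontrivial character $\chi$ of $\Delta$ is a \emph{unit branch} if $L_p(E,\chi,T)\in\Lambda(\Gamma)^\times$.
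\end{definition}

\begin{thm}\label{algebraic}
Suppose that $E$ has no complex multiplication, and let $p$ be a large prime of good ordinary reduction. For every unit branch $\chi$, and hence for at least $(\frac12-\varepsilon_p)(p-1)$ characters, we have
\[
\Sel(E/K_\infty)^\chi=0,
\]
and $\Sha(E/\QQ(\mu_{p^n}))(p)^\chi=0$ for all $n\geq1$. Moreover,
\[
\mu_\Gamma(\cC(E/K_\infty))\leq(\tfrac12+\varepsilon_p)(p-1).
\]
\end{thm}

For a cotorsion $\Lambda(\Gamma)$-module $M$, let $f_M$ denote a characteristic element of its dual. The group $\Delta\times\Gamma$ acts on $H^i(H,\Sel(E/F_\infty))$. We define the \emph{$\chi$-branch of the Akashi series} by
\[
f^\chi_{\Sel(E/F_\infty)}=\prod_{i\geq0}\big(f_{H^i(H,\Sel(E/F_\infty))^\chi}\big)^{(-1)^i},
\]
provided that these modules are cotorsion. The local groups $J_\ell$ in the next statement are defined in Section \ref{selmer}.

\begin{thm}\label{falsetate}
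Let $E$ and $p$ be as in Theorem \ref{algebraic}, and let $m>1$ be arbitrary. For every unit branch $\chi$, the series $f^\chi_{\Sel(E/F_\infty)}$ is defined, is not divisible by $p$, and satisfies
\[
f^\chi_{\Sel(E/F_\infty)}=\prod_{\ell\mid m,\ \ell\neq p}f_{J_\ell(K_\infty)^\chi}\pmod{\Lambda(\Gamma)^\times}.
\]
Furthermore $\mu_\Sigma(\cC(E/F_\infty))\leq(\frac12+\varepsilon_p)(p-1)$.
\end{thm}

\begin{remark}
These theorems are unconditional, but they fall short of proving that $\cC(E/F_\infty)\in\MHS$. That would follow from $\mu=0$ on all branches. We show in Section \ref{sums} that the estimate we use cannot give a proportion larger than one half.
\end{remark}

The proof multiplies the twisted $L$-values over a Galois-stable set of characters and compares the $p$-adic and archimedean sizes of the resulting integer. This is the elliptic analogue of the bounds for the relative class number and the $\mu$-invariant of $\QQ(\mu_p)$ due to Carlitz \cite{carlitz} and Mets\"ankyl\"a \cite{metsankyla}. Central values can vanish, and we control this with the theorems of Chinta \cite{chinta}. Chakravarthy \cite{chakravarthy} already combined Chinta's work with continued fractions, and the subtraction in Proposition \ref{deep} is taken from \cite[Proposition 2.3]{gengzhai}. The passage to Selmer groups uses Kato's divisibility \cite{kato}.

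\section{Character sums with small coefficients}\label{sums}

\begin{convention}
We fix embeddings of $\overline{\QQ}$ into $\mathbb C$ and $\overline{\QQ}_p$, and normalise $\ord_p(p)=1$. Characters of $\Delta$ are then both Dirichlet characters and $\ZZ_p^\times$-valued characters. We identify $\Delta$ with $\mu_{p-1}\subset\ZZ_p^\times$ when convenient. Since $\Delta$ is cyclic, its $\varphi(d)$ characters of order $d$ form a single Galois orbit.
\end{convention}

For a function $v\colon\Delta\to\ZZ$, put
\[
\hat v(\chi)=\sum_{\eta\in\Delta}\chi(\eta)v(\eta).
\]
This is an algebraic integer lying in $\ZZ_p$, and $\hat v(\chi^\sigma)=\hat v(\chi)^\sigma$ for $\sigma\in\Gal(\overline{\QQ}/\QQ)$.

\begin{prop}\label{norm}
Suppose that $|v(\eta)|\leq B$ for all $\eta\in\Delta$. Let $Y$ be a nonempty Galois-stable set of characters on which $\hat v$ does not vanish, and let $y=\#Y$. Then
\[
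\sum_{\chi\in Y}\ord_p\hat v(\chi)\leq y\Big(1-\frac{\log y}{2\log p}+\frac{\log B}{\log p}\Big).
\]
\end{prop}

\begin{proof}
The product $P=\prod_{\chi\in Y}\hat v(\chi)$ is a Galois-invariant nonzero algebraic integer. So it lies in $\ZZ\setminus\{0\}$, and $\ord_pP\leq\log|P|/\log p$. By Parseval's identity,
\[
\sum_{\chi\in Y}|\hat v(\chi)|^2\leq(p-1)\sum_{\eta\in\Delta}v(\eta)^2\leq p^2B^2.
\]
The inequality of arithmetic and geometric means now gives $|P|\leq(p^2B^2/y)^{y/2}$. Take logarithms.
\end{proof}

The valuations in the proposition are nonnegative integers. If $y$ is close to $p$ and $B=p^{o(1)}$, then at least about half of them are zero.

\begin{remark}
One half is optimal in this generality. Let $v(a)$ be the Legendre symbol of $1-a$, and let $\omega$ be the Teichm\"uller character. Then $\hat v(\omega^i)\equiv\sum_aa^i(1-a)^{(p-1)/2}\pmod p$. Expanding, we see that this is nonzero exactly when $i+j\equiv0\pmod{p-1}$ for some $0\leq j\leq(p-1)/2$. That happens for $(p+1)/2$ of the $p-1$ characters.
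\end{remark}

\section{Modular symbols}

\subsection{Integrality and size}

Let $g$ be the newform attached to $E$. Let $\Omega^+$ and $\Omega^-$ generate the intersections of the N\'eron lattice of $E$ with $\RR$ and $i\RR$. For $r\in\QQ$, define real numbers $[r]^\pm$ by
\[
2\pi i\int_{i\infty}^rg(z)\,dz=[r]^+\Omega^++[r]^-\Omega^-.
\]
They depend only on $r$ modulo $\ZZ$. As $g$ has real coefficients, $[-r]^\pm=\pm[r]^\pm$.

\begin{lem}\label{manin}
There are positive integers $D$ and $C$, depending only on $E$, such that $D[r]^\pm\in\ZZ$ for all $r\in\QQ$, and such that the integers
\[
s(r)=D\big([r]^++[r]^-\big)
\]
satisfy $|s(a/q)|\leq C\log q$ for all integers $a$ and all $q\geq2$.
\end{lem}

\begin{proof}
This is Manin's argument \cite{manin}. For $h\in\SL_2(\ZZ)$, the integral of $2\pi i\,g(z)\,dz$ from $h(0)$ to $h(\infty)$ depends only on the coset $\Gamma_0(N)h$. By the Manin--Drinfeld theorem, these finitely many integrals lie in $\QQ\Omega^++\QQ\Omega^-$. Let $D$ be a common denominator of their coordinates.

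Join $\infty$ to $a/q$ through the convergents of the continued fraction of $a/q$. There are $O(\log q)$ steps, and each step goes from $h(0)$ to $h(\infty)$ for some $h\in\SL_2(\ZZ)$. Both assertions follow.
\end{proof}

From now on we assume that $p\nmid6DN$. Let $\psi$ be a primitive character of conductor $q=p^n>1$, with Gauss sum $\tau(\psi)$. Birch's formula \cite[I, \S8]{mtt} and the parity of $[r]^\pm$ give
\begin{equation}\label{birch}
A(\psi):=\sum_{a\bmod q}\psi(a)\,s(a/q)=D\,\frac{\tau(\psi)L(E,\bar\psi,1)}{\Omega^{\pm}},\qquad\psi(-1)=\pm1.
\end{equation}
The functional equation of $L(E,\psi,s)$ has root number $\pm\psi(N)\tau(\psi)^2/q$, and $\tau(\psi)\tau(\bar\psi)=\pm q$. Therefore
\begin{equation}\label{symmetry}
A(\bar\psi)=\pm\psi(N)A(\psi).
\end{equation}

\subsection{Nonvanishing in characteristic zero}

We use the following two consequences of \cite[Theorems 1 and 2]{chinta}.

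\begin{thm}[Chinta]\label{chinta}
Let $E$ be an elliptic curve over $\QQ$.
\begin{enumerate}
\item For every $\epsilon>0$, the number of characters $\chi$ modulo a prime $p$ with $L(E,\chi,1)=0$ is $O_{E,\epsilon}(p^{7/8+\epsilon})$.
\item There is an integer $n_0\geq2$, independent of $p$, such that $L(E,\psi,1)\neq0$ for every large $p$ and every primitive character $\psi$ of conductor $p^{n_0}$.
\end{enumerate}
\end{thm}

Put $B=2Cn_0\log p$. For large $p$,
\begin{equation}\label{B}
\frac{\log B+1}{\log p}\leq\frac34\,\varepsilon_p.
\end{equation}
Let $Y$ be the set of nontrivial characters $\chi$ of $\Delta$ with $A(\chi)\neq0$, and let $Z$ be the set of all other characters of $\Delta$. Both sets are Galois-stable, because $s$ takes integer values. By \eqref{birch} and Theorem \ref{chinta}(1), for large $p$ we have
\begin{equation}\label{Z}
\#Z\leq p^{9/10}.
\end{equation}

\subsection{Nonvanishing modulo $p$}

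The next result does not require $p$ to be ordinary.

\begin{prop}\label{levelp}
For every large prime $p$,
\[
\sum_{\chi\in Y}\ord_pA(\chi)\leq\Big(\frac12+\frac34\varepsilon_p\Big)\#Y.
\]
Consequently $\tau(\chi)L(E,\bar\chi,1)/\Omega^{\pm}$ is a $p$-adic unit for at least $(\frac12-\varepsilon_p)(p-1)$ nontrivial characters $\chi$ modulo $p$.
\end{prop}

\begin{proof}
Apply Proposition \ref{norm} to $v(a)=s(a/p)$. We have $|v|\leq B$ by Lemma \ref{manin}, and $\hat v=A$ on $Y$. By \eqref{Z}, $\log\#Y\geq\log p-1$. The stated inequality now follows from \eqref{B}.

Each non-unit contributes at least $1$ to the sum. So the number of units is at least
\[
\Big(\frac12-\frac34\varepsilon_p\Big)\big(p-1-p^{9/10}\big).
\]
Since $p^{9/10}=o(p\,\varepsilon_p)$, this exceeds $(\frac12-\varepsilon_p)(p-1)$ for large $p$.
\end{proof}

\section{The $p$-adic $L$-function}

\subsection{The branches}

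Assume that $p$ is ordinary, and let $\alpha\in\ZZ_p^\times$ be the unit root of $X^2-a_p(E)X+p$. For $a\in\ZZ_p$, we interpret $s(a/p^n)$ by reducing $a$ modulo $p^n$. By \cite[I, \S10]{mtt}, the rule
\begin{equation}\label{measure}
\nu(a+p^n\ZZ_p)=\alpha^{-n}s(a/p^n)-\alpha^{-n-1}s(a/p^{n-1})\qquad(n\geq1)
\end{equation}
defines a $\ZZ_p$-valued measure on $\ZZ_p^\times=\Delta\times\Gamma$. The branch $L_p(E,\chi,T)$ is the element of $\Lambda(\Gamma)$ corresponding to the measure
\[
\nu_\chi(U)=D^{-1}\sum_{\eta\in\Delta}\chi(\eta)\,\nu(\eta U)\qquad(U\subset\Gamma\text{ compact open}).
\]
Its constant term is $\nu_\chi(\Gamma)$, and every value of $\nu_\chi$ has valuation at least $\mu_\chi$. If $\chi\neq1$, the second term of \eqref{measure} with $n=1$ sums to zero against $\chi$. Hence
\begin{equation}\label{constant}
L_p(E,\chi,0)=(D\alpha)^{-1}A(\chi)\qquad(\chi\neq1).
\end{equation}
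So a nontrivial $\chi$ is a unit branch if and only if $A(\chi)\in\ZZ_p^\times$. By \eqref{symmetry}, the set of unit branches is closed under $\chi\mapsto\bar\chi$.

When the constant term vanishes, we pass to a deeper level. The essential point is that this level is independent of $p$.

\begin{prop}\label{deep}
Let $p$ be large and let $d\mid p-1$. There is a function $v\colon\Delta\to\ZZ$ with $|v|\leq B$ such that, for every $\chi$ of order $d$,
\[
\hat v(\chi)\neq0\qquad\text{and}\qquad\mu_\chi\leq\ord_p\hat v(\chi).
\]
\end{prop}

\begin{proof}
Let $q=p^{n_0}$, and fix one character $\chi_0$ of order $d$. For $a\in\Gamma$, put
\[
S(a)=\sum_{\eta\in\Delta}\chi_0(\eta)\,s(\eta a/q).
\]
This depends only on $a$ modulo $q$. Choose a character $\psi_1$ of $\Gamma$ of conductor $q$. Then $\chi_0\psi_1$ is primitive modulo $q$. By \eqref{birch} and Theorem \ref{chinta}(2),
\[
\sum_{a\in\Gamma/(1+q\ZZ_p)}\psi_1(a)S(a)=A(\chi_0\psi_1)\neq0.
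\]
This sum would vanish if $S(a)$ depended only on $a$ modulo $q/p$. So there are $a,a'\in\Gamma$ with $a\equiv a'\pmod{q/p}$ and $S(a)\neq S(a')$. Define
\[
v(\eta)=s(\eta a/q)-s(\eta a'/q).
\]
Lemma \ref{manin} gives $|v|\leq B$. We have $\hat v(\chi_0)\neq0$, so by Galois conjugation $\hat v(\chi)\neq0$ for every $\chi$ of order $d$.

The terms of level $q/p$ in \eqref{measure} are the same for $\eta a$ and $\eta a'$. Therefore, for every $\chi$,
\[
\hat v(\chi)=D\alpha^{n_0}\big(\nu_\chi(a+q\ZZ_p)-\nu_\chi(a'+q\ZZ_p)\big).
\]
The right side has valuation at least $\mu_\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}

Part (1) follows from Proposition \ref{levelp} and \eqref{constant}.

For part (2), apply Proposition \ref{norm} to the function in Proposition \ref{deep} and the set of characters of order $d$, and use \eqref{B}. If $\varphi(d)>(\log p)^4$, then $\log\varphi(d)/(2\log p)>\varepsilon_p$. The $\varphi(d)$ nonnegative integers $\mu_\chi$ then have sum less than $\varphi(d)$, so one of them is zero.

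For part (3), we have $\mu_\chi\leq\ord_pA(\chi)$ for $\chi\in Y$ by \eqref{constant}. The set $Z$ is a union of Galois orbits, so part (2) gives $\sum_{\chi\in Z}\mu_\chi\leq2\,\#Z$. By Proposition \ref{levelp} and \eqref{Z}, for large $p$,
\[
\sum_\chi\mu_\chi\leq\Big(\frac12+\frac34\varepsilon_p\Big)(p-1)+2p^{9/10}\leq\Big(\frac12+\varepsilon_p\Big)(p-1).
\]
This proves the theorem. \qed

\section{The Selmer groups}\label{selmer}

For the rest of the paper, $E$ has no complex multiplication and $p$ is a large prime of good ordinary reduction. By Serre \cite{serre}, the Galois representation on $T_pE$ has image $\GL_2(\ZZ_p)$. So $\Gal(\overline{\QQ}/K)$ acts on $E[p]$ with image $\SL_2(\FF_p)$, and $E(K)[p]=0$. A pro-$p$ group acting on a nonzero discrete $p$-primary module has a nonzero fixed point. Hence
\begin{equation}\label{notorsion}
\Ep(L)=0\quad\text{for every Galois pro-$p$ extension $L/K$.}
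\end{equation}

Let $S$ be a finite set of primes containing those dividing $pN$. For an algebraic extension $L/\QQ$ unramified outside $S$ and infinity, let $G_S(L)$ be the Galois group over $L$ of the maximal such extension. Put
\[
J_\ell(L)=\varinjlim_{L'}\bigoplus_{x\mid\ell}H^1(L'_x,E)(p),
\]
where $L'$ runs over the number fields in $L$. Then $\Sel(E/L)$ is the kernel of
\[
\lambda_S(L)\colon H^1(G_S(L),\Ep)\longrightarrow\bigoplus_{\ell\in S}J_\ell(L).
\]

\begin{thm}[Kato, Greenberg]\label{kato}
Under the assumptions of this section:
\begin{enumerate}
\item $\cC(E/K_\infty)$ is $\Lambda(\Gamma)$-torsion, and its characteristic ideal in $\Lambda(\Delta\times\Gamma)$ contains the $p$-adic $L$-function of $E$;
\item $H^2(G_S(K_\infty),\Ep)=0$, and $\lambda_S(K_\infty)$ is surjective;
\item $\cC(E/K_\infty)$ has no nonzero finite $\Lambda(\Gamma)$-submodule.
\end{enumerate}
\end{thm}

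For (1), see \cite[Theorem 17.4]{kato}. For (2), see \cite[Theorem 12.4]{kato} and \cite[Lemma 4.6]{greenberg}. Part (3) is \cite[Proposition 4.14]{greenberg}, which applies because $E(K)[p]=0$.

Conventions in (1) differ by the involution $\sigma\mapsto\sigma^{-1}$ of $\Delta\times\Gamma$. This is harmless here: the involution preserves both the set of unit branches and the sum of the $\mu$-invariants.

\begin{proof}[Proof of Theorem \ref{algebraic}]
Let $\chi$ be a unit branch. The dual of $\Sel(E/K_\infty)^\chi$ is a direct summand of $\cC(E/K_\infty)$. By Theorem \ref{kato}(1), its characteristic ideal is the unit ideal, so it is finite. By Theorem \ref{kato}(3), it is zero.

By \eqref{notorsion}, restriction embeds $\Sel(E/\QQ(\mu_{p^n}))$ in $\Sel(E/K_\infty)$. So $\Sel(E/\QQ(\mu_{p^n}))^\chi$ vanishes, and with it its quotient $\Sha(E/\QQ(\mu_{p^n}))(p)^\chi$.

Finally, Theorem \ref{kato}(1) gives $\mu_\Gamma(\cC(E/K_\infty))\leq\sum_\chi\mu_\chi$, and Theorem \ref{analytic}(3) bounds this sum.
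\end{proof}

\section{False Tate curve extensions}

Fix $m>1$. Let $S$ be the set of primes dividing $pNm$, and let $S'$ be the set of primes other than $p$ dividing $m$. The following descent is the standard one of \cite{hv,zerbes}. We include it to show that it needs no assumption about $\MHS$. It rests on the $\Delta\times\Gamma$-equivariant diagram
\[
\begin{CD}
H^1(G_S(F_\infty),\Ep)^H @>>> \bigoplus_{\ell\in S}J_\ell(F_\infty)^H\\
@A{\beta}AA @AA{\gamma=\bigoplus\gamma_\ell}A\\
H^1(G_S(K_\infty),\Ep) @>{\lambda_S(K_\infty)}>> \bigoplus_{\ell\in S}J_\ell(K_\infty).
\end{CD}
\]

\begin{lem}\label{local}
Every $\gamma_\ell$ is surjective. Its kernel is $J_\ell(K_\infty)$ for $\ell\in S'$, is finite for $\ell=p$, and is zero otherwise.
\end{lem}

\begin{proof}
Let $w$ be a prime of $F_\infty$ above $\ell$, with decomposition group $H_w$ in $H$.

If $\ell\in S'$, then $F_{\infty,w}$ contains the unramified $\ZZ_p$-extension of $\QQ_\ell$ and has ramification index divisible by $p^\infty$. Its absolute Galois group thus has order prime to $p$, so $J_\ell(F_\infty)=0$.

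If $\ell\nmid pm$, then $F_\infty/K_\infty$ is unramified at $w$. The completion of $K_\infty$ at the prime below $w$ has no unramified extension of degree $p$, so $H_w=1$. By Shapiro's lemma, $\gamma_\ell$ is an isomorphism.

If $\ell=p$, let $D_w$ be the $p$-primary part of the group of points of the reduction of $E$ over the residue field of $w$. By \cite[Lemma 4.10]{zerbes}, which rests on the theory of Coates and Greenberg, $\gamma_p$ has kernel $H^1(H_w,D_w)$ and cokernel $H^2(H_w,D_w)$. The cokernel is zero, since $H_w$ is a closed subgroup of $\ZZ_p$.

The group $\Gal(\QQ_p(\mu_{p^\infty})/\QQ_p)$ acts on $H_w$ by the cyclotomic character, so $H_w$ is the commutator subgroup of $\Gal(F_{\infty,w}/\QQ_p)$. The maximal abelian subextension of $F_{\infty,w}/\QQ_p$ is therefore the totally ramified field $\QQ_p(\mu_{p^\infty})$. So the residue field of $w$ is $\FF_p$, and both $D_w$ and $H^1(H_w,D_w)$ are finite.
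\end{proof}

\begin{prop}\label{descent}
We have $H^i(H,\Sel(E/F_\infty))=0$ for $i\geq1$. There is an exact sequence of $\Delta\times\Gamma$-modules
\[
0\longrightarrow\Sel(E/K_\infty)\longrightarrow\Sel(E/F_\infty)^H\longrightarrow\ker(\gamma_p)\oplus\bigoplus_{\ell\in S'}J_\ell(K_\infty)\longrightarrow0.
\]
\end{prop}

\begin{proof}
By \eqref{notorsion} and inflation-restriction, $\beta$ is an isomorphism. The lower row of the diagram is surjective by Theorem \ref{kato}(2). The exact sequence now follows from Lemma \ref{local}.

Put $W=H^1(G_S(F_\infty),\Ep)$, and let $W'$ be its image under $\lambda_S(F_\infty)$. As $\gamma$ is surjective, so is the upper row of the diagram. In particular $W^H\to(W')^H$ is onto, so $H^1(H,\Sel(E/F_\infty))$ embeds in $H^1(H,W)$.

The group $H$ has cohomological dimension one. The Hochschild--Serre spectral sequence therefore embeds $H^1(H,W)$ in $H^2(G_S(K_\infty),\Ep)$, which is zero by Theorem \ref{kato}(2). The cohomology of $H$ in degrees at least $2$ vanishes as well.
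\end{proof}

\begin{proof}[Proof of Theorem \ref{falsetate}]
For $\ell\neq p$, the module $J_\ell(K_\infty)$ is cofinitely generated over $\ZZ_p$ by \cite[Proposition 4.3]{zerbes}. So it is cotorsion with $\mu$-invariant zero. Take $\chi$-parts in Proposition \ref{descent}. The first term vanishes by Theorem \ref{algebraic}, and $\ker(\gamma_p)$ is finite. This gives the assertions about the Akashi series.

For the last assertion, write $M=\cC(E/F_\infty)$, and let $M(p)$ be its $p$-primary submodule. By Proposition \ref{descent}, $H_0(H,M)$ is $\Lambda(\Gamma)$-torsion with the same $\mu$-invariant as $\cC(E/K_\infty)$, and $H_1(H,M)=0$. So we have an exact sequence
\[
0\longrightarrow H_1(H,M/M(p))\longrightarrow H_0(H,M(p))\longrightarrow H_0(H,M).
\]
Since $H\cong\ZZ_p$, the first term is isomorphic to a subgroup of $M/M(p)$, and so has no $p$-torsion. The second term is $p$-primary. Hence the first term is zero.

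By \cite[Corollary 1.7]{howson}, $p^{\mu_\Sigma(M)}$ is the $\Sigma$-Euler characteristic of $M(p)$. The Hochschild--Serre spectral sequence then gives
\[
\mu_\Sigma(M)=\mu_\Gamma\big(H_0(H,M(p))\big)-\mu_\Gamma\big(H_1(H,M(p))\big)\leq\mu_\Gamma(\cC(E/K_\infty)).
\]
Theorem \ref{algebraic} completes the proof.
\end{proof}

\end{document}
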